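\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dbar}{\bar\partial}

\begin{document}
\title[Genus and branching of $J$--holomorphic curves]{Area Bounds the Genus and Branching of $J$--holomorphic Curves in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} Let $W$ be a closed almost Hermitian manifold of any dimension. We prove that a simple $J$--holomorphic curve in $W$ of genus $g$ and area $A$ satisfies $g+\delta\leq(\kappa A-1)^{2}$, where $\delta$ measures its singularities and $\kappa$ depends on $J$ only through a $C^{1}$ bound. Two distinct curves meet at most $2\kappa^{2}A_{1}A_{2}$ times, counted with multiplicity. Neither genericity of $J$ nor a symplectic form is required. The quadratic order is optimal, and for H\"older continuous $J$ no genus bound exists. Applications are given to finite--energy curves over regular contact manifolds, and to special Lagrangian and associative cones.

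\vspace{.2in}

{\bf math reviews subject classification:} 32 Q65, \ 53 D45, \ 53 D10

\section{Introduction}

The genus of a projective algebraic curve, the number of its singular points, and the Puiseux exponents at each of them are all at most quadratic in its degree. For pseudoholomorphic curves, the local part of the comparison with algebraic geometry is well established. McDuff [9], Micallef and White [11] and Sikorav [13] showed how to transform a $J$--holomorphic germ into an algebroid one. Harris and Wysocki [6] carried the comparison to the ends of finite--energy curves over a contact three--manifold, near recurrent periodic orbits at which the Reeb flow preserves $J$. Such results attach classical invariants to each singular point or end. They do not say how large these invariants can be, or how many handles and singular points a curve of given area can carry. Indeed there is no local bound: the curves $w^{2}=\varepsilon\prod_{j}(z-z_{j})$ have bounded area and arbitrary genus in a fixed bidisc. This article supplies the global part of the comparison.

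In dimension four the adjunction formula settles the matter. In higher dimensions homology imposes no such constraint. One homology class may contain embedded symplectic surfaces of arbitrarily large genus, each holomorphic for some tame structure. The question is whether this can happen for a {\em single} smooth $J$. It bears on the foundations of the subject, since Gromov's compactness theorem [5] assumes a bound on the genus as well as the area.

Doan and Walpuski [3] asked whether Castelnuovo's bound on the genus has an analogue in almost complex geometry. For generic $J$ in dimension at least eight, the index formula gives a bound. In dimension six the index does not depend on the genus. There they proved finiteness for curves of index zero under a rigidity hypothesis, which holds generically by work of Wendl [15], and they treated primitive and Fano classes for generic $J$ in [4]. These proofs go by compactness and give no estimate. The lack of a bound for non--generic $J$ is also a difficulty that Doan, Ionel and Walpuski [2] had to circumvent in proving the Gopakumar--Vafa finiteness conjecture. We know of no earlier bound for arbitrary smooth $J$ in dimension greater than four.

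Let $(W,J)$ be a closed smooth almost complex manifold of dimension $2n\geq4$, with a $J$--invariant Riemannian metric. By a ``curve'' we mean a $J$--holomorphic map $u:\Sigma\to W$ of a closed connected Riemann surface which is simple, i.e., neither constant nor multiply covered. Its genus is written $g(u)$ and its area $A(u)$. If a symplectic form $\omega$ tames $J$, the metric can be chosen so that $A(u)=\int u^{*}\omega$. Each singular point has an algebroid model in $\C^{n}$, and $\delta(u)$ denotes the sum of the $\delta$--invariants of generic plane projections of these models. The same projections define the number $I(u_{1},u_{2})$ of intersections of two curves, each point counting at least once. Precise definitions are in section two.

\vspace{.1in}

{\bf Theorem 1} (cf. section 3) {\em There is a constant $\kappa>0$ such that every curve $u$ in $W$ satisfies
\[g(u)+\delta(u)\leq(\kappa A(u)-1)^{2},\]
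and any two curves with different images satisfy
\[I(u_{1},u_{2})\leq2\kappa^{2}A(u_{1})A(u_{2}).\]
One constant serves for any $C^{1}$--bounded family of structures $J$ with uniformly equivalent metrics.}

\vspace{.1in}

Plane curves in $\CP^{n}$ show that both orders of growth are optimal. The theorem removes the genus hypothesis from Gromov's compactness theorem for simple curves, and it bounds their Puiseux exponents by the square of the area.

The proof takes place on the complex surface $\Sigma\times\Sigma$. We construct a ``secant map'' from the complement of the diagonal in $W\times W$ to a projective space. It is not holomorphic, but its $\dbar$--derivative stays bounded up to the diagonal. After a fixed multiple of the area form is added, the pull--back of the Fubini--Study form is therefore non--negative on complex lines. Its square is then non--negative, and the integral of the square can be computed in cohomology. The model is the algebraic use of nef classes on the product of a curve with itself (cf. [8], section 1.5). At singular points we adapt Demailly's comparison argument for Lelong numbers [1].

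Some control of the first derivatives of $J$ is necessary.

\vspace{.1in}

{\bf Theorem 2} (cf. section 4) {\em There is an almost complex structure on $\CP^{3}$, tamed by the Fubini--Study form, smooth off a line and of class $C^{0,\alpha}$ for every $\alpha<1$, which has smooth embedded holomorphic curves of degree two and unbounded genus.}

\vspace{.1in}

The last section treats two models. The first is the symplectisation of a contact manifold whose Reeb flow is a free circle action preserving $J$. This is the global form of the case of trivial return map in [6], now in any dimension. There the genus and all branching, including that at the periodic orbits, are bounded by the square of the energy (Theorem 3). The second is the six--sphere, where $\kappa$ can be computed. We find that a connected link of a special Lagrangian cone in $\C^{3}$, or of an associative cone in $\R^{7}$, has genus at most $(4\Theta-1)^{2}$, where $\Theta$ is the density of the cone (Theorem 4). No claim is made here about symplectisations in which the Reeb flow does not preserve $J$.

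\section{Local model of the branching}

Two situations will be handled together. Either $u_{1}=u_{2}=u$ is a single curve, or $u_{1}$ and $u_{2}$ are curves with different images. Let $\Sigma_{1},\Sigma_{2}$ be their domains and put $S=\Sigma_{1}\times\Sigma_{2}$. Let $D\subset S$ be the diagonal in the first situation, and empty in the second. Define
\[Z=\{(p,q)\in S\setminus D \ | \ u_{1}(p)=u_{2}(q)\}\cup\{(p,p)\in D \ | \ du(p)=0\}.\]
This set is finite ([10], sections 2.4, 2.5 and Appendix E). We use the theorem of Micallef and White in the following form ([11]; [10], Theorem E.1.1).

\vspace{.1in}

{\em Let $u$ be a nowhere locally constant $J$--holomorphic map of a possibly disconnected Riemann surface, sending distinct points $p_{1},\dots,p_{k}$ to $x$. Then there are a $C^{1}$ chart $\Psi$ centred at $x$ with values in $\C^{n}$, and $C^{1}$ charts $\zeta_{j}$ centred at $p_{j}$, all with complex linear differential at the centre, such that each $\Psi\circ u\circ\zeta_{j}^{-1}$ is a complex polynomial map.}

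\vspace{.1in}

Fix $(p,q)\in Z$. Let $P(\zeta)$ and $Q(\zeta')$ be the polynomials representing $u_{1}$ near $p$ and $u_{2}$ near $q$. Set
\[G_{0}(\zeta,\zeta')=\begin{cases}Q(\zeta')-P(\zeta)&\text{if }(p,q)\notin D,\\[2pt]
\big(P(\zeta')-P(\zeta)\big)/(\zeta'-\zeta)&\text{if }(p,q)\in D.\end{cases}\]
This is a holomorphic map into $\C^{n}$. Since $Z$ is finite, the origin is an isolated zero. The next statement is classical (cf. [12]).

\begin{lemma}
For every linear map $\pi:\C^{n}\to\C^{2}$ outside a proper algebraic subset, there is $c>0$ such that $|\pi G_{0}|\geq c|G_{0}|$ near the origin.
\end{lemma}

\begin{proof}
Near the origin, the closure in $\C^{2}\times\CP^{n-1}$ of the graph of $[G_{0}]$ is an irreducible analytic surface. Its fibre over the origin is a proper analytic subset, hence a projective variety of dimension at most one. For generic $\pi$, the projectivised kernel has codimension two and misses this fibre. The ratio $|\pi G_{0}|/|G_{0}|$ is then bounded below on a neighbourhood of the fibre.
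\end{proof}

\begin{definition}
Let $e(p,q)$ be the local degree at the origin of $\pi G_{0}:\C^{2}\to\C^{2}$, for $\pi$ as in Lemma 1. In the first and second situations respectively, put
\[\delta(u)=\frac12\sum_{(p,q)\in Z}e(p,q),\qquad I(u_{1},u_{2})=\sum_{(p,q)\in Z}e(p,q).\]
\end{definition}

The degree is positive because $\pi G_{0}$ is holomorphic. It does not depend on $\pi$, since it is locally constant on a connected set of projections. Lemma 3 will show that it does not depend on the charts either.

These numbers are the usual invariants of the projected plane germs (cf. [14]). Off $D$, the number $e(p,q)$ is the intersection multiplicity of the branches $\pi P$ and $\pi Q$. On $D$ it is twice the $\delta$--invariant of the branch $\pi P$. Thus $\delta(u)$ is an integer, to which every singular point contributes at least one. If $\pi P$ has multiplicity $m$ and characteristic exponents $\beta_{1}<\dots<\beta_{k}$, and $d_{j}=\gcd(m,\beta_{1},\dots,\beta_{j})$, then
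\[e(p,p)=\sum_{j=1}^{k}(d_{j-1}-d_{j})(\beta_{j}-1)\geq\beta_{k}-1 .\]
A bound on $\delta(u)$ therefore leaves only finitely many possibilities for the Puiseux data and the mutual linking of the projected branches.

\section{Positivity on the product of two curves}

Fix a smooth embedding $W\subset\R^{N}$. For $x\in W$, let $\hat J(x)$ be the orthogonal projection of $\R^{N}$ onto $T_{x}W$ followed by $J_{x}$, extended complex linearly to $\C^{N}$. Define
\[\Phi:W\times W\to\C^{N},\qquad\Phi(x,y)=\big(1-i\hat J(x)\big)(y-x).\]
Give $W\times W$ the product metric and the product almost complex structure, and write $\dbar\Phi(v)=\frac12(d\Phi(v)+i\,d\Phi(Jv))$.

\begin{lemma}
The map $\Phi$ vanishes exactly on the diagonal, and there is $\Lambda>0$ such that
\[|\dbar\Phi(v)|\leq\Lambda\,|\Phi|\,|v|\tag{1}\]
for all tangent vectors $v$. The constant $\Lambda$ is uniform for $C^{1}$--bounded $J$ and uniformly equivalent metrics.
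\end{lemma}

\begin{proof}
The real part of $\Phi$ is $y-x$, so $|\Phi|\geq|y-x|$. For $v=(v_{1},v_{2})$,
\[d\Phi(v)=\big(1-i\hat J(x)\big)(v_{2}-v_{1})-i\,d\hat J(v_{1})(y-x).\]
The operator $1-i\hat J(x)$ annihilates $v_{1}+iJv_{1}$, and $1-i\hat J(y)$ annihilates $v_{2}+iJv_{2}$. Hence
\[2\dbar\Phi(v)=i\big(\hat J(y)-\hat J(x)\big)(v_{2}+iJv_{2})-i\big(d\hat J(v_{1})+i\,d\hat J(Jv_{1})\big)(y-x).\tag{2}\]
Both terms are at most a constant times $|y-x||v|$.
\end{proof}

From now on $\kappa=\Lambda^{2}/\pi$. Let $a_{j}$ be the area form induced on $\Sigma_{j}$ by $u_{j}$, and put
\[\Omega=\mathrm{pr}_{1}^{*}a_{1}+\mathrm{pr}_{2}^{*}a_{2},\qquad\|v\|^{2}=\Omega(v,iv)\quad(v\in TS).\]
Thus $\Omega$ is a smooth non--negative $(1,1)$--form on $S$, and $\|v\|$ is the length of $d(u_{1}\times u_{2})(v)$. Since each $a_{j}$ lives on a surface, $\Omega$ is closed. This is why no symplectic form on $W$ is needed.

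Let $L=\mathcal O(D)$, with its canonical holomorphic section $\sigma$ vanishing along $D$. If $D$ is empty, $L$ is trivial and $\sigma=1$. Define
\[F=\Phi\circ(u_{1}\times u_{2}),\qquad G=F/\sigma .\]

\begin{lemma}
$(a)$ The quotient $G$ extends to a Lipschitz section of $L^{-1}\otimes\C^{N}$ with zero set $Z$. Off $D$ it is smooth and, in any holomorphic trivialisation of $L$, satisfies $|\dbar G(v)|\leq\Lambda|G|\|v\|$.

$(b)$ For each $(p,q)\in Z$ there are a complex linear map $\Pi:\C^{N}\to\C^{2}$ and $c>0$ such that $|\Pi G|\geq c|G|$ near $(p,q)$, and $\Pi G$ has local degree $e(p,q)$ there.
\end{lemma}

\begin{proof}
$(a)$ The inequality follows from (1), because $u_{1}\times u_{2}$ and $\sigma$ are holomorphic. Near a point of $D$, use the same holomorphic coordinate on both factors, written $z$ and $z'$, and trivialise $L$ so that $\sigma=z'-z$. Both $F$ and $\dbar F$ vanish on $D$. Taylor's formula gives
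\[F=\sigma f(z)+R,\qquad f=(1-iJ)\frac{\partial u}{\partial(\mathrm{Re}\,z)},\]
with $R=O(|\sigma|^{2})$ and $dR=O(|\sigma|)$. So $R/\sigma$ tends to zero along $D$ and has bounded derivative. Hence $G$ is Lipschitz and equals $f$ on $D$, and $f$ vanishes exactly where $du$ does.

$(b)$ Let $x=u_{1}(p)$, and take the charts of section two. The map
\[\iota=(1-iJ_{x})\circ d\Psi(x)^{-1}:\C^{n}\to\C^{N}\]
is complex linear and injective. Since $\Psi^{-1}$ is $C^{1}$, as $y,y'\to x$ we have
\[\Phi(y,y')=\iota\big(\Psi(y')-\Psi(y)\big)+o\big(|\Psi(y')-\Psi(y)|\big).\]
If $(p,q)\notin D$, trivialise $L$ by $\sigma$. If $(p,q)\in D$, choose $z$ with $dz=d\zeta$ at $p$, so that $(\zeta'-\zeta)/(z'-z)\to1$. In both cases
\[G=\iota G_{0}+o(|G_{0}|)\]
off $D$, and on $D$ by continuity. Take $\Pi$ such that $\pi=\Pi\iota$ is as in Lemma 1. Then $\Pi G=\pi G_{0}+o(|\pi G_{0}|)$. This gives the lower bound. It also shows that the linear homotopy from $\Pi G$ to $\pi G_{0}$ has no zero near $(p,q)$ other than $(p,q)$ itself. The charts preserve orientation, so the degrees agree.
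\end{proof}

For a real $2$--form $\beta$ on $S$, not necessarily of type $(1,1)$, write $\beta\geq0$ if $\beta(v,iv)\geq0$ for all $v$. Let $\varpi$ be the Fubini--Study form, normalised so that a line has area one. For a nowhere vanishing map $H$ into $\C^{k}$, put
\[\eta_{H}=\frac{\mathrm{Im}\langle H,dH\rangle}{|H|^{2}},\qquad\text{so that}\qquad d\eta_{H}=2\pi[H]^{*}\varpi .\]
Here the Hermitian product is antilinear in its first argument. A pair $(\varphi,\eta)$, consisting of a real function and a real $1$--form, will be said to have ``defect at most $c$'' if
\[|\eta(iv)-d\varphi(v)|\leq c\|v\|\quad\text{for all }v.\]

\begin{lemma}
$(a)$ If $\beta\geq0$ then $\beta\wedge\beta\geq0$, and $\beta\wedge\beta'\geq0$ for every non--negative $(1,1)$--form $\beta'$.

$(b)$ If $|\dbar H(v)|\leq\Lambda_{H}|H|\|v\|$ for all $v$, then $d\eta_{H}\geq-2\Lambda_{H}^{2}\Omega$, and $(\log|H|,\eta_{H})$ has defect at most $2\Lambda_{H}$.

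$(c)$ If $(t,\theta)$ has defect at most $c$, then $dt\wedge\theta\geq-\frac12c^{2}\Omega$.
\end{lemma}

\begin{proof}
$(a)$ The hypothesis says that $\beta^{1,1}$ is non--negative. On a complex surface,
\[\beta\wedge\beta=\beta^{1,1}\wedge\beta^{1,1}+2\beta^{2,0}\wedge\overline{\beta^{2,0}},\qquad\beta\wedge\beta'=\beta^{1,1}\wedge\beta',\]
and each term on the right is non--negative.

$(b)$ Write $b'=\partial H(v)$ and $b''=\dbar H(v)$, so that $dH(v)=b'+b''$ and $dH(iv)=i(b'-b'')$. If $\perp$ denotes the component orthogonal to $\C H$, then
\[d\eta_{H}(v,iv)=2\,\frac{|b'^{\perp}|^{2}-|b''^{\perp}|^{2}}{|H|^{2}},\qquad
\eta_{H}(iv)-d\log|H|(v)=-2\,\frac{\mathrm{Re}\langle H,b''\rangle}{|H|^{2}} .\]

$(c)$ The hypothesis, applied to $iv$, also gives $|\theta(v)+dt(iv)|\leq c\|v\|$. Therefore
\begin{align*}
(dt\wedge\theta)(v,iv)&=dt(v)\theta(iv)-dt(iv)\theta(v)\\
&\geq dt(v)^{2}-c|dt(v)|\|v\|+dt(iv)^{2}-c|dt(iv)|\|v\|\geq-\tfrac12c^{2}\|v\|^{2}.\qedhere
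\end{align*}
\end{proof}

Since $G$ is only Lipschitz along $D$, a word on regularity is needed. The forms below are built from smooth forms, Lipschitz functions, and pull--backs of smooth forms by Lipschitz maps. They and their exterior derivatives are locally bounded. The Leibniz rule, Stokes' theorem, the representation of cohomology classes and the degree formula all hold for such forms (cf. [16], chapters IX and X). One sees this by mollifying the maps, whose first derivatives then converge boundedly almost everywhere. Pointwise inequalities are meant off the null set $D$, where everything is smooth.

\begin{proposition}
In the cohomology of $S$,
\[\big(\kappa[\Omega]-[D]\big)^{2}\geq\sum_{(p,q)\in Z}e(p,q).\]
\end{proposition}

\begin{proof}
On $S\setminus Z$ the section $G$ identifies $L$ with the pull--back of the tautological line bundle by $[G]:S\setminus Z\to\CP^{N-1}$. So $[G]^{*}\varpi$ represents $-[D]$ there. By Lemmas 3$(a)$ and 4$(b)$,
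\[[G]^{*}\varpi\geq-\kappa\Omega .\]
We will modify this form near $Z$, almost preserving the inequality, in such a way that the local degrees appear in its square. Fix $0<\varepsilon<1$.

\vspace{.1in}

{\em Step 1: a model near a point of $Z$.} Choose disjoint small closed coordinate balls centred at the points of $Z$. Let $B$ be one of them, with holomorphic coordinates $z\in\C^{2}$, on which $L$ is trivialised and Lemma 3$(b)$ holds. For $0<s\leq1$ put
\[H_{s}=(\Pi G,s):B\to\C^{3}\setminus\{0\}.\]
Since $|G|\leq c^{-1}|H_{s}|$, we have $|\dbar H_{s}(v)|\leq\Lambda'|H_{s}|\|v\|$ with $\Lambda'$ independent of $s$.

Let $\eta_{0}=2\,\mathrm{Im}\langle z,dz\rangle$. The pair $(|z|^{2},\eta_{0})$ has defect zero, and $d\eta_{0}$ is a K\"ahler form. Choose $C$ with $C\,d\eta_{0}\geq2\Lambda'^{2}\Omega$ on $B$. With a constant $K$ to be fixed shortly, define
\[\varphi'=(1-\varepsilon)\log|H_{s}|+C|z|^{2}-K,\qquad\eta'=(1-\varepsilon)\eta_{H_{s}}+C\eta_{0}.\]
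By Lemma 4$(b)$, $d\eta'\geq0$. On the punctured ball, the pair
\[t=\log|G|-\varphi',\qquad\theta=\eta_{G}-\eta'\]
has defect at most $c_{1}=2\Lambda+2\Lambda'$.

\vspace{.1in}

{\em Step 2: gluing.} Choose $T>0$ and a smooth non--decreasing function $\rho$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[T,\infty)$, with $\frac12c_{1}^{2}\,d\rho/dt\leq2\pi\varepsilon$. Near $\partial B$, $|G|$ is bounded below and $|H_{s}|$ is bounded above. We may therefore fix $K$ so that $t\geq T$ near $\partial B$ for all $s$. On the other hand $|H_{s}|\geq c|G|$, so
\[t\leq\varepsilon\log|G|+\mathrm{const},\]
with a constant independent of $s$. Hence $t\leq0$ on every sufficiently small concentric ball $B'$, for all $s$.

It follows that $\tilde\eta=\eta'+\rho(t)\theta$ is defined on the whole of $B$. It equals $\eta_{G}$ near $\partial B$ and $\eta'$ on $B'$. By Lemma 4$(b)$ and $(c)$,
\[d\tilde\eta=\rho\,d\eta_{G}+(1-\rho)\,d\eta'+\frac{d\rho}{dt}\,dt\wedge\theta\geq-2\pi(\kappa+\varepsilon)\Omega .\]
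Let $\gamma$ be the closed form on $S$ equal to $d\tilde\eta/2\pi$ on each ball and to $[G]^{*}\varpi$ elsewhere. Restriction from $H^{2}(S;\R)$ to the complement of finitely many balls is injective, so $[\gamma]=-[D]$. The form
\[\tau=(\kappa+\varepsilon)\Omega+\gamma\]
satisfies $\tau\geq0$ on all of $S$. By Lemma 4$(a)$, $\tau\wedge\tau\geq0$, and so
\[\big((\kappa+\varepsilon)[\Omega]-[D]\big)^{2}=\int_{S}\tau\wedge\tau\geq\sum_{B'}\int_{B'}\tau\wedge\tau .\tag{3}\]

\vspace{.1in}

{\em Step 3: the local degrees.} On $B'$ we have
\[\tau=(1-\varepsilon)[H_{s}]^{*}\varpi+\Omega',\qquad\Omega'=(\kappa+\varepsilon)\Omega+\frac{C}{2\pi}d\eta_{0}.\]
The form $\Omega'$ is smooth, non--negative, of type $(1,1)$ and independent of $s$. As $[H_{s}]^{*}\varpi\geq-(\Lambda'^{2}/\pi)\Omega$, Lemma 4$(a)$ gives
\[\int_{B'}\tau\wedge\tau\geq(1-\varepsilon)^{2}\int_{B'}[H_{s}]^{*}(\varpi^{2})-\frac{2\Lambda'^{2}}{\pi}\int_{B'}\Omega\wedge\Omega' .\]
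Now $[H_{s}]^{*}(\varpi^{2})$ is the pull--back by $\Pi G$ of the volume form on $\C^{2}$ with density
\[\frac{2s^{2}}{\pi^{2}(s^{2}+|y|^{2})^{3}} .\]
This density has total mass one, and as $s\to0$ it tends to zero uniformly outside any neighbourhood of the origin. The map $\Pi G$ has no zero on $\partial B'$. By the degree formula and Lemma 3$(b)$,
\[\lim_{s\to0}\int_{B'}[H_{s}]^{*}(\varpi^{2})=e(p,q).\]
The left side of (3) depends neither on $s$ nor on the balls $B'$. Let $s\to0$, then shrink the balls $B'$ to points, and finally let $\varepsilon\to0$.
\end{proof}

It remains to evaluate the square. In both situations $[\Omega]^{2}=2A(u_{1})A(u_{2})$. For a single curve $u$ we also have $[\Omega]\cdot[D]=2A(u)$ and $[D]^{2}=2-2g(u)$, so the proposition reads
\[2\kappa^{2}A(u)^{2}-4\kappa A(u)+2-2g(u)\geq2\delta(u).\]
For two different curves $D$ is empty. Together with the uniformity in Lemma 2, this proves our main result.

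\begin{theorem}
Let $\Lambda$ satisfy $(1)$, and let $\kappa=\Lambda^{2}/\pi$. Then
\[g(u)+\delta(u)\leq(\kappa A(u)-1)^{2},\qquad I(u_{1},u_{2})\leq2\kappa^{2}A(u_{1})A(u_{2})\]
for every curve $u$, and for all curves $u_{1},u_{2}$ with different images. The constant is uniform for $C^{1}$--bounded $J$ and uniformly equivalent metrics.
\end{theorem}

Since $g+\delta$ is an integer, it vanishes when $\kappa A<1$. Hence $g+\delta\leq\kappa^{2}A^{2}$ in all cases. We record two consequences.

$(i)$ Let $J_{k}\to J$ smoothly. Any sequence of simple $J_{k}$--holomorphic curves of bounded area has bounded genus. By Gromov's theorem [5], a subsequence converges to a stable $J$--holomorphic map.

$(ii)$ Let $(W,\omega)$ be a closed symplectic six--manifold, and let $\beta\in H_{2}(W;\mathbb Z)$ be either primitive with $c_{1}(\beta)=0$, or such that $c_{1}(\beta)>0$. The Gopakumar--Vafa invariants of $\beta$ in genus $g$ are then signed counts of embedded genus $g$ curves for generic compatible $J$ (Zinger [17]; cf. [4]). Taking $J$ generic in a fixed $C^{1}$--neighbourhood, we see that they vanish for $g>\kappa^{2}\omega(\beta)^{2}$, with $\kappa$ independent of $\beta$. We do not treat divisible classes with $c_{1}(\beta)=0$, where multiple covers contribute.

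\section{$\Lambda=\infty$: H\"older structures on $\CP^{3}$}

Let $\ell\subset\CP^{3}$ be the line $z_{2}=z_{3}=0$. The complement of the line $z_{0}=z_{1}=0$ is the total space of $V=\mathcal O(1)\oplus\mathcal O(1)$ over $\ell$. Suppose that $b$ assigns to each point of $V$ an antilinear map from the tangent line of $\ell$ to the vertical tangent space. If $J_{0}$ is the standard structure and $\mathrm{pr}:V\to\ell$ is the projection, then
\[J_{b}=J_{0}+b\circ d\,\mathrm{pr}\]
is an almost complex structure. The graph of a local section $w$ is $J_{b}$--holomorphic precisely when $b=-2i\dbar w$ along it.

For $k\geq2$, let $\Sigma_{k}\to\ell$ be a double cover of genus $k$. Choose a smooth section $w_{k}$ of the pull--back of $V$ with three properties:
\begin{itemize}
\item it is odd under the covering involution;
\item near each ramification point it equals $(\zeta,0)$, in an odd holomorphic coordinate $\zeta$ and a holomorphic frame of $V$;
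\item it has no other zeros.
\end{itemize}
Such a section exists. Away from the ramification points, odd sections are sections of a real rank four bundle over a surface, and ${\mathbb S}^{3}$ is $2$--connected.

The section $w_{k}$ embeds $\Sigma_{k}$ in $V$. The image $C_{k}$ is $J_{0}$--holomorphic near the ramification points, and is locally a graph elsewhere. So $-2i\dbar w_{k}$ is smooth along $C_{k}$, and extends to a smooth compactly supported $b_{k}$ on $V$. Then $C_{k}$ is $J_{b_{k}}$--holomorphic.

Let $s=(z_{0},z_{1})$, a nowhere vanishing holomorphic section of $V$. The lines $2^{-k}s$ are pairwise disjoint and converge to $\ell$. The biholomorphism $w\mapsto2^{-k}s+\varepsilon_{k}w$ carries $C_{k}$ to a surface $C_{k}'$, and $b_{k}$ to
\[b_{k}'(w)=\varepsilon_{k}\,b_{k}\big((w-2^{-k}s)/\varepsilon_{k}\big).\]
For fixed $k$, as $\varepsilon_{k}\to0$, the size of $b_{k}'$ is $O(\varepsilon_{k})$ and its first derivatives stay bounded. Its $C^{0,\alpha}$ norm is therefore $O(\varepsilon_{k}^{1-\alpha})$.

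Fix a small $c>0$. Choose $\varepsilon_{k}$ so that the $C^{0,1-1/k}$ norm of $b_{k}'$ is at most $c\,2^{-k}$, and so that the sets $C_{k}'\cup\mathrm{supp}\,b_{k}'$ are pairwise disjoint and converge to $\ell$. Then $b=\sum b_{k}'$ converges in $C^{0,\alpha}$ for every $\alpha<1$, and is smooth off $\ell$. The structure $J_{b}$ extends by $J_{0}$ to $\CP^{3}$ and is tame when $c$ is small. Each $C_{k}'$ is $J_{b}$--holomorphic. It has degree two, being homotopic to a double cover of $\ell$. We have obtained the following.

\begin{theorem}
There is a tame almost complex structure on $\CP^{3}$, smooth off a line and of class $C^{0,\alpha}$ for all $\alpha<1$, with a smooth embedded holomorphic curve of degree two and genus $k$ for every $k\geq2$.
\end{theorem}

The smooth structures $J_{b_{k}'}$ also show that the constant in Theorem 1 is not uniform on any $C^{0,\alpha}$--neighbourhood of $J_{0}$.

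\section{The models of a contact circle bundle and the six--sphere}

Let $(M,\lambda)$ be a closed contact manifold of dimension $2n-1\geq3$, all of whose Reeb orbits have minimal period one. Write $X$ for the Reeb field and $\phi_{t}$ for its flow. Let $j$ be a complex structure on $\ker\lambda$, compatible with $d\lambda$, such that $\mathcal L_{X}j=0$. Extend it to $J$ on $\R\times M$ by $J\partial_{a}=X$, where $a$ is the real coordinate. The energy of a $J$--holomorphic map $\tilde\psi$ from a punctured closed Riemann surface is
\[E=\sup_{h}\int\tilde\psi^{*}d(h\lambda),\]
taken over smooth non--decreasing functions $h(a)$ with values in $[0,1]$.

Let $W$ be the quotient of $M\times\CP^{1}$ by the relation $(\phi_{t}(p),w)\sim(p,e^{2\pi it}w)$. It is a sphere bundle over the orbit space of $M$. The map $(a,p)\mapsto[p,e^{2\pi a}]$ identifies $\R\times M$ with the complement of the sections $w=0$ and $w=\infty$. Since $j$ descends to the orbit space, $J$ extends smoothly to $W$. It acts by $j$ on the horizontal spaces of the connection $\lambda$, and in the standard way on the fibres. With $h=|w|^{2}/(1+|w|^{2})$, the form
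\[\omega=d\big((1+h)\lambda\big)=(1+h)\,d\lambda+dh\wedge\lambda\]
extends to a symplectic form on $W$ compatible with $J$. Each fibre has area one, and is the closure of the cylinder over a periodic orbit.

If $E<\infty$, then $\int\tilde\psi^{*}\omega\leq2E$. By removal of singularities ([10], Theorem 4.1.2), $\tilde\psi$ extends to a closed curve $u$ in $W$. The invariants of $u$ at the punctures record the branching of the ends of $\tilde\psi$ about their limiting orbits. For instance, when $n=2$ the intersection multiplicity of $u$ with the fibre at a puncture is the winding number of that end about the orbit, in the framing given by the nearby orbits. Theorem 1 now applies with $A(u)\leq2E$.

\begin{theorem}
For $(M,\lambda,j)$ as above there is a constant $K=4\kappa^{2}$ with the following property. If $\tilde\psi$ is a connected simple curve of finite energy $E$, with extension $u$, then
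\[g(u)+\delta(u)\leq KE^{2},\]
where $\delta$ includes the contributions of the punctures. If $\tilde\psi$ is not the cylinder over a given periodic orbit, it meets that cylinder at most $KE$ times, counted with multiplicity and including the punctures.
\end{theorem}

For $n=2$, bounds of this form also follow from intersection theory in the four--manifold $W$. That argument is not available for $n\geq3$.

\vspace{.1in}

Our second model is ${\mathbb S}^{6}\subset\R^{7}$, with the round metric and the structure $J_{x}v=x\times v$ given by the octonionic cross product. No symplectic form tames it. Here $\hat J(x)v=x\times v$ for all $v\in\R^{7}$, and
\[\Phi(x,y)=y-x-i\,x\times y .\]
By (2),
\[2\dbar\Phi(0,v_{2})=i\,(y-x)\times(v_{2}+iJv_{2}),\]
so that $|\dbar\Phi(0,v_{2})|\leq|y-x||v_{2}|/\sqrt2$. Since $\Phi(y,x)=-\Phi(x,y)$, the same estimate holds for $(v_{1},0)$. Adding the two,
\[|\dbar\Phi(v)|\leq|y-x|\,\frac{|v_{1}|+|v_{2}|}{\sqrt2}\leq|\Phi||v| .\]
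Thus $\Lambda=1$ and $\kappa=1/\pi$.

An oriented three--dimensional cone in $\R^{7}$ is associative precisely when its link is $J$--holomorphic. Special Lagrangian cones in $\C^{3}\subset\R^{7}$ are associative, after a rotation of the phase (cf. [7]). The density at the vertex of the cone over a curve $u$ is $\Theta=A(u)/4\pi$, so that $\kappa A(u)=4\Theta$.

\begin{theorem}
Let $u$ be a curve in ${\mathbb S}^{6}$ whose cone has density $\Theta$. Then
\[g(u)+\delta(u)\leq(4\Theta-1)^{2}.\]
In particular, a smooth connected link of an associative cone in $\R^{7}$, or of a special Lagrangian cone in $\C^{3}$, has genus at most $(4\Theta-1)^{2}$.
\end{theorem}

Consequently only finitely many topological types of such links occur below any given density.

\section{references}

\noindent[1] Demailly, J.--P. {\em Monge--Amp\`ere operators, Lelong numbers and intersection theory}, in ``Complex Analysis and Geometry'', Plenum (1993) 115--193

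\noindent[2] Doan, A., Ionel, E.--N. and Walpuski, T. {\em The Gopakumar--Vafa finiteness conjecture}, arXiv:2103.08221

\noindent[3] Doan, A. and Walpuski, T. {\em Castelnuovo's bound and rigidity in almost complex geometry}, Adv. Math. 379 (2021) 107550

\noindent[4] Doan, A. and Walpuski, T. {\em Counting embedded curves in symplectic $6$--manifolds}, Comment. Math. Helv. 98 (2023) 693--769

\noindent[5] Gromov, M. {\em Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985) 307--347

\noindent[6] Harris, A. and Wysocki, K. {\em Branch structure of $J$--holomorphic curves near periodic orbits of a contact manifold}, Trans. Amer. Math. Soc. 360 (2008) 2131--2152

\noindent[7] Harvey, R. and Lawson, H. B. {\em Calibrated geometries}, Acta Math. 148 (1982) 47--157

\noindent[8] Lazarsfeld, R. {\em Positivity in Algebraic Geometry I}, Springer 2004

\noindent[9] McDuff, D. {\em Singularities of $J$--holomorphic curves in almost complex $4$--manifolds}, J. Geom. Anal. 2 (1992) 249--266

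\noindent[10] McDuff, D. and Salamon, D. {\em $J$--holomorphic Curves and Symplectic Topology}, second edition, Amer. Math. Soc. 2012

\noindent[11] Micallef, M. and White, B. {\em The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. Math. 141 (1995) 35--85

\noindent[12] Pham, F. and Teissier, B. {\em Fractions lipschitziennes d'une alg\`ebre analytique complexe et saturation de Zariski}, \'Ecole Polytechnique 1969

\noindent[13] Sikorav, J.--C. {\em Singularities of $J$--holomorphic curves}, Math. Z. 226 (1997) 359--373

\noindent[14] Wall, C. T. C. {\em Singular Points of Plane Curves}, Cambridge 2004

\noindent[15] Wendl, C. {\em Transversality and super--rigidity for multiply covered holomorphic curves}, Ann. Math. 198 (2023) 93--230

\noindent[16] Whitney, H. {\em Geometric Integration Theory}, Princeton 1957

\noindent[17] Zinger, A. {\em A comparison theorem for Gromov--Witten invariants in the symplectic category}, Adv. Math. 228 (2011) 535--574

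\end{document}
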